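\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Billiard dynamics for slow solitons of the nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that narrow, slow solitons of the mass-subcritical Schr\"odinger equation with Dirichlet conditions follow billiard trajectories, in every dimension and on Lipschitz tables. The reflections are elastic to all orders in the speed, over times longer than any power of its inverse.
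\end{abstract}

\maketitle

\section{Introduction}
\noindent
Let $D\subset\R^N$, $N\geq1$, be a connected open set, and consider the problem
\begin{equation}\label{nls}
\begin{cases}
i\partial_t\psi+\Delta\psi+|\psi|^{p-1}\psi=0 & \text{in }\R\times D,\\
\psi=0 & \text{on }\R\times\partial D,
\end{cases}
\qquad 1<p<1+\frac4N .
\end{equation}
Equations of this type describe light beams in self-focusing media, and the boundary condition models a hard wall. We extend all functions by zero outside $D$, write $\|\cdot\|$ for the norm of $H^1(\R^N)$ and set
\[
S(\varphi)=\frac12\|\varphi\|^2-\frac1{p+1}\int|\varphi|^{p+1}.
\]
Every datum in $H^1_0(D)$ generates a solution $\psi\in L^\infty(\R;H^1_0(D))\cap W^{1,\infty}(\R;H^{-1}(D))$ with $\|\psi(t)\|_2=\|\psi(0)\|_2$ and $S(\psi(t))\leq S(\psi(0))$ for all $t$ \cite[Sections 3.3--3.4]{caz}. We call any such $\psi$ a \emph{weak solution}; uniqueness will not be needed. Let $Q$ be the unique positive radial $H^1$ solution of $-\Delta Q+Q=Q^p$ \cite{kwong}. When $D=\R^N$, the datum $e^{i\xi\cdot x}Q(x-a)$ generates a soliton with velocity $2\xi$. By the results of Cazenave and Lions \cite{cl} and Weinstein \cite{w1,w2},
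\begin{equation}\label{wein}
\inf_{\gamma,a}\|\varphi-e^{i\gamma}Q(\cdot-a)\|^2\leq C\big(S(\varphi)-S(Q)\big)
\end{equation}
whenever $\|\varphi\|_2=\|Q\|_2$ and the right-hand side is small.

In a smooth, slowly varying potential, solitons are known to move like classical particles. This was proved by Bronski and Jerrard \cite{bj} and Keraani \cite{ker}, who combined \eqref{wein} with the balance laws, and by Fr\"ohlich, Gustafson, Jonsson and Sigal \cite{fgjs} by modulation theory. For small Schwartz potentials, and under spectral hypotheses, Bambusi and Maspero \cite{bm} showed that the mechanical energy of the soliton is almost conserved over all polynomial time scales.

The classical motion that corresponds to a hard wall is the billiard flow. Whether solitons follow it has been examined numerically by Katsaounis and Mitsotakis \cite{km}, by Landoulsi, Roudenko and Yang \cite{lry}, and by Cuevas-Maraver, Kevrekidis and Zhang \cite{ckz}. The last paper proposes the study of \emph{solitary wave billiards}. For a saturable nonlinearity, it finds particle-like motion with finite-size corrections at low speed, and substantial radiation at high speed. The rigorous results on reflection that we know of are one-dimensional. The integrable cubic equation on a half-line is solved by a method of images \cite{bh}, and slow solitons on metric graphs are studied in \cite{cn}. A reflection on a half-line is the same as a collision of two solitons with opposite phases. Such interactions were analysed by Holmer and Lin \cite{hl}. In the work closest to ours, Moutinho \cite{mou} proved, for polynomial nonlinearities on the line, that one slow collision is elastic to all orders in the speed. For $N\geq2$ we are not aware of a proof of the law of reflection, even for one bounce on a flat wall. The purpose of this paper is to derive the billiard dynamics in every dimension and for any number of bounces.

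We assume that the complement of $D$ is not too thin, in the sense that for some $\mu>0$
\begin{equation}\label{thick}
|B_1(x)\setminus D|\geq\mu\qquad\text{for every }x\notin D,
\end{equation}
and we consider data such that
\begin{equation}\label{data}
\|\psi(0)-e^{i\xi_0\cdot x}Q(\cdot-a_0)\|\leq v^m,\qquad |\xi_0|=v,
\end{equation}
where $v>0$ is small and $m\geq3$. Then $S_0:=S(\psi(0))=S(Q)+\frac12v^2\|Q\|_2^2+O(v^m)$. Applying \eqref{wein} to $\psi(t)\|Q\|_2/\|\psi(t)\|_2$, we find $\gamma(t)$ and a centre $a(t)$, with $\gamma(0)=\xi_0\cdot a_0$ and $a(0)=a_0$, such that
\begin{equation}\label{orb}
\|e^{-it}\psi(t)-e^{i\gamma(t)}Q(\cdot-a(t))\|\leq Cv\qquad\text{for all }t\in\R.
\end{equation}
The error in \eqref{orb} is as large as the velocity. This estimate would therefore allow the first impact to turn all the kinetic energy into radiation or internal vibrations. Our first result excludes this to all orders, without any smoothness of $\partial D$.

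\begin{theorem}\label{T1}
For every $n\in\mathbb N$ there are $m$ and $v_0>0$, depending only on $N,p,\mu,n$, with the following property. If $D$ satisfies \eqref{thick} and $\psi$ is a weak solution satisfying \eqref{data} with $v\leq v_0$, then
\[
\inf_{\gamma\in\R,\ a\in\R^N,\ |\xi|=v}\|\psi(t)-e^{i(\gamma+\xi\cdot x)}Q(\cdot-a)\|\leq v^n
\]
at every time $|t|\leq v^{-n}$ at which $\operatorname{dist}(a(t),\R^N\setminus D)\geq m|\log v|$.
\end{theorem}

\noindent
The proof is given in Section \ref{S2}. The wall is neither small nor slowly varying, the nonlinearity is in general not smooth, and in a bounded domain radiation does not disperse. We split the solution itself according to its frequencies in time. We show that the splitting is almost exact, and that the number of quasi-particles in the fast part, in the sense of Bogoliubov, is almost conserved. Weinstein's coercivity estimate provides both the gap between slow and fast frequencies and the positivity of this number. The principle that a gap freezes the fast degrees of freedom is classical; see \cite{bgg,nen}.

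Next, let $\Omega$ be a connected Lipschitz domain with compact boundary, or a half-space, and let $\nu$ be its outer normal. Polygons, the stadium, Sinai tables and exteriors of obstacles are included. A Lipschitz curve $q:\R\to\overline\Omega$ is a \emph{generalized billiard trajectory} if $|\dot q|=1$ a.e.\ and the following holds: whenever $B$ is an open ball and $e\in\R^N$ satisfies $e\cdot\nu\leq0$ a.e.\ on $\partial\Omega\cap B$, the function $e\cdot q$ is convex on every interval on which $q\in B$. Thus the speed is constant, and the only force is an inward normal reaction of the wall. This is a weak form of the elastic bounce problem of \cite{bp,sch}. We take
\begin{equation}\label{regime}
D=\Omega/\eps,\qquad a_0=q_0/\eps,\qquad \xi_0=ve_0,\qquad v=v(\eps)\leq\eps^{\varsigma},\qquad \lim_{\eps\to0}\eps|\log v|=0,
\end{equation}
where $q_0\in\Omega$, $|e_0|=1$ and $\varsigma>0$ are fixed. For small $\eps$, the last condition ensures that the soliton, cut off near the wall, satisfies \eqref{data}. The position of the soliton on the table is
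\[
q^\eps(s)=\eps\, a\Big(\frac{s}{2\eps v}\Big).
\]

\begin{theorem}\label{T2}
For every $\varsigma>0$ and $n\in\mathbb N$ there is $m$ such that any family of weak solutions satisfying \eqref{data} and \eqref{regime} has the following properties.
\begin{enumerate}
\item[(i)] Suppose that the billiard trajectory $q$ issued from $(q_0,e_0)$ has finitely many reflections in $[0,s_*]$, all transversal and at points near which $\partial\Omega$ is $C^1$. Then $q^\eps\to q$ uniformly on $[0,s_*]$ as $\eps\to0$.
\item[(ii)] In general, if $\eps_j\to0$, $|s_j|\leq\eps_j^{-n}$ and $q^{\eps_j}(s_j)$ is bounded, then a subsequence of $q^{\eps_j}(s_j+\cdot)$ converges locally uniformly on $\R$ to a generalized billiard trajectory.
\end{enumerate}
\end{theorem}

\noindent
Part (ii) covers grazing, gliding and corners, where the limit need not be unique, and it remains valid after polynomially many bounces. For $v=\eps$, the function $\Psi(s,y)=(2\eps^2)^{-1/(p-1)}\psi(s/(2\eps^2),y/\eps)$ solves $i\partial_s\Psi+\frac12\Delta\Psi+|\Psi|^{p-1}\Psi=0$ in $\Omega$. In that case the theorem describes solitons of large mass and unit speed for a fixed equation on a fixed table. We make no claim for $v$ independent of $\eps$, or for data less well prepared than \eqref{data}.

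For a flat wall the description is global in time. This gives a result of the type of \cite{mou} in every dimension and for oblique collisions. We write $x^*=(x_1,\dots,x_{N-1},-x_N)$.

\begin{corollary}\label{C}
Let $n\in\mathbb N$, let $e_0$ be a unit vector with negative last component, and let $a_0=(0,\dots,0,1/v)$. Let $\Psi$ solve the equation in \eqref{nls} on $\R^N$ with datum $\varphi(x)-\varphi(x^*)$, where $\varphi=e^{ive_0\cdot x}Q(\cdot-a_0)$. If $v$ is small, then for every $t\geq Cv^{-2}$ there are $\gamma,a$ such that $\Psi(t)$ is within $v^n$ in $H^1$ of $\tilde\varphi(x)-\tilde\varphi(x^*)$, where $\tilde\varphi=e^{i(\gamma+ve_0^*\cdot x)}Q(\cdot-a)$ and $a_N>0$.
\end{corollary}

\noindent
Theorem \ref{T2} and Corollary \ref{C} are proved in Section \ref{S3}. As in \cite{bj}, the limit motion is read from the balance of mass and momentum, once the fast part is known to be negligible.

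\subsection*{Notations}
\begin{enumerate}
\item $f(z)=|z|^{p-1}z$, $\alpha=\min\{1,p-1\}$ and $\la t\ra=1+|t|$.
\item We identify $\mathbb C$ with $\R^2$, write $J$ for multiplication by $i$, and set $\la\varphi,h\ra=\operatorname{Re}\int\varphi\bar h$. Derivatives of $f$ are taken in the real sense, so $f'(z)$ is a symmetric $2\times2$ matrix.
\item $\|\cdot\|_q$ is the $L^q$ norm, $\|\cdot\|_*$ is the norm of $H^{-1}(D)$, and $\Delta_D$ is the Dirichlet Laplacian.
\item For a function of time, $g=\cO_Y(\rho)$ means that $\|g(t)\|_Y\leq C\rho\la t\ra^C$ for all $t\in\R$. We omit $Y$ if it is $H^1$ or $\R$, and write $\cO_{-1}$ if it is $H^{-1}(\R^N)$. The symbol $O$ has its usual meaning.
\item In Section \ref{S2}, constants may depend on $N,p,\mu$ and on the parameters fixed along the proof, but not on $v$, $D$, $\psi$ or the time $t_0$. We always take $v$ small in terms of these constants.
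\end{enumerate}

\section{Proof of Theorem \ref{T1}}\label{S2}

\subsection{Preliminary tools}

\subsubsection{The ground state and its linearization}
The function $Q$ is smooth and strictly decreasing in $|x|$, satisfies $ce^{-2|x|}\leq Q\leq Ce^{-|x|}$, and each of its derivatives is bounded by a multiple of $Q$. Let
\[
L=1-\Delta-f'(Q),\qquad \Lambda Q=\frac{Q}{p-1}+\frac{x\cdot\nabla Q}{2},\qquad
\cZ=\operatorname{span}_\R\{iQ,\ \partial_jQ,\ ix_jQ,\ \Lambda Q\}.
\]
The kernel of $L$ is spanned by $iQ$ and the $\partial_jQ$ \cite{kwong,w1}. Moreover $L(ix_jQ)=-2i\partial_jQ$ and $L\Lambda Q=-Q$, so
\begin{equation}\label{nil}
L\cZ\subset J\ker L .
\end{equation}
Since $\la\Lambda Q,Q\ra=(\frac1{p-1}-\frac N4)\|Q\|_2^2>0$, the form $\la J\cdot,\cdot\ra$ is nondegenerate on $\cZ$. Let $\Pi$ be the projection onto $\cZ$ defined by $\la J(w-\Pi w),z\ra=0$ for all $z\in\cZ$. It is bounded from $H^{-1}(\R^N)$ to $H^1$, and it commutes with $JL$ by \eqref{nil}. Weinstein's theorem \cite[Theorem 2.5]{w1}, together with \cite{kwong}, states that $\la Lw,w\ra\geq c\|w\|^2$ if $\Pi w=0$. Hence there are $c_0,C_0>0$ such that
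\begin{equation}\label{coer}
\la\tilde Lw,w\ra:=\la Lw,w\ra+C_0\|\Pi w\|_2^2\geq c_0\|w\|^2\qquad\text{for all }w\in H^1(\R^N),
\end{equation}
where $\tilde L=L+C_0\Pi^*\Pi$. We fix $\lambda=c_0/40$.

\subsubsection{The nonlinearity}
By the inequalities of H\"older and Sobolev,
\begin{equation}\label{hold}
\|(f'(\varphi)-f'(\tilde\varphi))h\|_{(p+1)/p}\leq C(1+\|\varphi\|+\|\tilde\varphi\|)^p\|\varphi-\tilde\varphi\|^\alpha\|h\|,
\end{equation}
and $L^{(p+1)/p}\subset H^{-1}(\R^N)$. Set $\Theta(z,h)=f(z+h)-f(z)-f'(z)h$. For $z$ in a bounded subset of $\mathbb C$ and all $h\in\mathbb C$,
\begin{equation}\label{theta}
|z|^{1-\alpha}|\Theta(z,h)|\leq C(|h|^2+|h|^{p+1}).
\end{equation}
For $p>2$ this is Taylor's formula. For $p\leq2$, homogeneity gives $|\Theta(z,h)|\leq C|z|^{p-2}|h|^2$.

\subsubsection{Frequencies in time}
In order to take Fourier transforms in $t$, we complexify $\R^2$ to $\mathbb C^2$. We denote the new imaginary unit by $\ii$ and the Hermitian $L^2$ product by $(\cdot,\cdot)$. The matrix $\sigma=-\ii J$ is Hermitian, $\sigma^2=1$ and $J\partial_t=\sigma\,\ii\partial_t$. The \emph{spectrum} of a function of polynomial growth is the support of its Fourier transform in time, with the convention that $e^{-\ii\tau t}$ has spectrum $\{\tau\}$. Under multiplication by a function with compact spectrum, spectra add. A Fourier multiplier with symbol in $C_c^\infty(\R;\mathcal L(Y,Y'))$ is a convolution with a Schwartz kernel, so it maps $\cO_Y(\rho)$ to $\cO_{Y'}(\rho)$.

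Fix a real even $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$. Let $P$, $\tilde P$ and $P_+$ be the multipliers with symbols
\[
\chi(\tau/\lambda),\qquad \chi(\tau/(4\lambda)),\qquad (1-\chi(\tau/\lambda))\mathbf 1_{\{\tau>0\}}.
\]
The operator $P_+$ is bounded on $L^2(\R;Y)$ for any Hilbert space $Y$, and its kernel decays rapidly away from the origin. For such $Y$ it follows that
\begin{equation}\label{hilb}
g=\cO_Y(\rho)\quad\Longrightarrow\quad\int_t^{t+1}\|P_+g\|_Y^2=\cO(\rho^2).
\end{equation}

\subsection{Preliminary results}
The function $u=e^{-it}\psi$ solves $J\partial_tu=S'(u)=(1-\Delta)u-f(u)$ in $H^{-1}(D)$. We define its slow and fast parts by
\[
U=Pu,\qquad\eta=u-U=\zeta+\bar\zeta,\qquad\zeta=P_+u,
\]
where the bar denotes conjugation in $\mathbb C^2$. Given $t_0\in\R$, we may translate time and space and multiply $u$ by a constant phase so that $t_0=0$, $a(t_0)=0$ and $\gamma(t_0)=0$. We call this the \emph{frame of $t_0$}. The symbol $\cO$ always refers to this frame.

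\begin{lemma}\label{L1}
In the frame of any $t_0$ we have $Q\leq C_1v$ outside $D$, and $\|u(t)-Q\|+|a(t)|\leq Cv\la t\ra$. In particular $\|\eta\|+\|\partial_tU\|\leq Cv$ at all times.
\end{lemma}

\begin{proof}
If $x\notin D$, then $|\nabla Q|\leq CQ$, \eqref{thick} and \eqref{orb} give $Q(x)^2\leq C\int_{B_1(x)\setminus D}Q^2\leq Cv^2$. Thus $D$ contains a ball $B_{c|\log v|}(0)$. Since $S'$ is Lipschitz on bounded sets and vanishes on the orbit of $Q$, we have $\|\partial_tu\|_*\leq Cv$. Hence
\[
\|e^{i\gamma(t)}Q(\cdot-a(t))-Q\|_{H^{-1}(B_1(0))}\leq Cv\qquad\text{for }|t|\leq1 .
\]
The map $(e^{i\gamma},a)\mapsto e^{i\gamma}Q(\cdot-a)\in H^{-1}(B_1(0))$ takes the value $Q$ only at $(1,0)$, has injective differential there, and tends to $0$ as $|a|\to\infty$. Therefore $|e^{i\gamma(t)}-1|+|a(t)|\leq Cv$ for $|t|\leq1$. Summing over unit intervals gives the second bound. The last assertion follows because $P$ preserves constants.
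\end{proof}

\noindent
We next compare $u$ with the solitons of the whole space. Let $Q_\beta=(1+\beta)^{1/(p-1)}Q(\sqrt{1+\beta}\,\cdot)$ and
\begin{equation}\label{sol}
\Sigma(t,x)=e^{i(\gamma+\xi\cdot x+(\beta-|\xi|^2)t)}Q_\beta(x-a-2\xi t),\qquad|(\gamma,a,\xi,\beta)|\leq Cv .
\end{equation}
Then $J\partial_t\Sigma=S'(\Sigma)$ in $\R^N$, $\Sigma-Q=\cO(v)$, $|\partial_t\Sigma|\leq Cv|\Sigma|$ and $\partial_t^k\Sigma=\cO(v^k)$ for every $k$. The kernel of $P$ has vanishing moments of all positive orders, so Taylor's formula gives $(1-P)\Sigma=\cO(v^k)$ for every $k$.

\begin{lemma}\label{L2}
Let $k\geq1$. In the frame of $t_0$, suppose that $B_{10k|\log v|}(0)\subset D$, and let $h=u-\Sigma$ with $\Sigma$ as in \eqref{sol}. Then $h=\cO(v^k)$ in each of the following cases:
\begin{enumerate}
\item[(a)] $t_0$ is the initial time and $\|h(0)\|\leq v^{3k}$;
\item[(b)] $\Pi h(0)=0$ and $\eta=\cO(v^k)$.
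\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta\in C_c^\infty(D)$ be a cut-off with uniformly bounded derivatives, equal to $1$ for $|x|\leq10k|\log v|-1$. For fixed $z\in\cZ$, the products of $1-\theta$ with $z$, $\Sigma$, $\partial_t\Sigma$ and $\partial_t^2\Sigma$ are $\cO(v^{3k})$. For $|t|\leq1/v$ this follows from exponential decay, and for $|t|\geq1/v$ from $1\leq(v|t|)^{3k}$.

We know that $h=\cO(v)$. It suffices to show that $h=\cO(v^j)$, with $j\in[1,k]$ real, implies $h=\cO(v^{j+\alpha/2}+v^k)$. By \eqref{hold},
\begin{equation}\label{eqh}
J\partial_th=S'(u)-S'(\Sigma)=Lh+\cO_{-1}(v^{j+\alpha})\qquad\text{in }D.
\end{equation}
Testing with $\theta z$ gives $\la Jh(t),z\ra=\int_0^t\la h,Lz\ra+\cO(v^{j+\alpha})$. We use this first for $z\in\ker L$ and then, by \eqref{nil}, for all $z\in\cZ$. The result is $\Pi h=\cO(v^{j+\alpha})$.

In case (a), let $y=\la J\theta\partial_t\Sigma,h\ra=\la S'(\Sigma),h\ra+\cO(v^{3k})$. From $J\partial_t^2\Sigma=S''(\Sigma)\partial_t\Sigma$, the first equality in \eqref{eqh}, and \eqref{theta}, we get
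\[
\dot y=\la\Theta(\Sigma,h),\partial_t\Sigma\ra+\cO(v^{3k})=\cO(v^{2j+1}).
\]
So $y=\cO(v^{2j+1})$. Since $S(u)\leq S_0\leq S(\Sigma)+Cv^{3k}$, it follows that
\[
\tfrac12\la Lh,h\ra=S(u)-S(\Sigma)-\la S'(\Sigma),h\ra+\cO(v^{2j+\alpha})\leq\cO(v^{2j+\alpha}),
\]
and \eqref{coer} gives $h=\cO(v^{j+\alpha/2})$.

In case (b), the function $\tilde h=u-\theta\Sigma$ takes values in $H^1_0(D)$, and $(\tilde L-J\partial_t)\tilde h=\cO_{-1}(v^{j+\alpha})$ in $D$. By \eqref{coer}, the operator $\tilde L-\tau\sigma:H^1_0(D)\to H^{-1}(D)$ is uniformly invertible for $|\tau|\leq c_0/2$. Applying the multiplier $\chi(\tau/\lambda)(\tilde L-\tau\sigma)^{-1}$ gives $P\tilde h=\cO(v^{j+\alpha})$. Finally $(1-P)\tilde h=\eta-\theta(1-P)\Sigma=\cO(v^k)$.
\end{proof}

\noindent
Near the wall we need a positive profile that satisfies the boundary condition. In the frame of $t_0$, set
\[
F_0=Q^p\,\mathbf 1_{\{Q>4C_1v\}},\qquad\phi=(1-\Delta_D)^{-1}F_0,\qquad V_0=f'(\phi),\qquad L_\phi=1-\Delta_D-V_0,\qquad\kappa=v^\alpha .
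\]

\begin{lemma}\label{L3}
We have $0<\phi\leq Q\leq\phi+C_1v$ in $D$, $\|\phi-Q\|\leq C\kappa$ and $|\phi^p-F_0|\leq C\kappa\phi$.
\end{lemma}

\begin{proof}
In $D$ we have $0\leq(1-\Delta)(Q-\phi)\leq(4C_1v)^p\leq C_1v$, and $0\leq Q\leq C_1v$ outside $D$. The maximum principle gives the first claim. The function $(1-\Delta_D)^{-1}Q^p$ is the orthogonal projection of $Q$ onto $H^1_0(D)$, so it lies within $Cv$ of $Q$ by \eqref{orb}. Together with $\|Q^p-F_0\|_2\leq Cv^{p-1}$, this gives the second claim. Where $Q>4C_1v$ we have $Q\leq2\phi$ and $|\phi^p-Q^p|\leq CvQ^{p-1}\leq C\kappa Q$. Elsewhere $F_0=0$ and $\phi^p\leq Cv^{p-1}\phi$.
\end{proof}

\begin{lemma}\label{L4}
Fix $\tau_0\in(0,\lambda]$. For $h\in H^1_0(D;\mathbb C^2)$ and $F=(L_\phi-\tau\sigma)h$ we have
\begin{align}
\|h\|&\leq C\|F\|_* &&\text{if }\tau_0\leq|\tau|\leq10\lambda,\label{gap}\\
\|h\|_2^2&\leq C_2(\sigma h,h)+C_3\|F\|_*^2 &&\text{if }\tau\geq\lambda.\label{krein}
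\end{align}
\end{lemma}

\begin{proof}
Let $|\tau|\geq\tau_0$, and let $o(1)$ refer to $v\to0$. By Lemma \ref{L3}, $\|V_0-f'(Q)\|_{L^\infty(D)}=o(1)$. By Lemma \ref{L1}, each fixed $z\in\cZ$ is within $o(1)$ of an element of $H^1_0(D)$. Testing $F$ with this element gives
\[
\tau_0|(\sigma h,z)|\leq|(h,Lz)|+o(1)\|h\|+C\|F\|_* .
\]
Taking first $z\in\ker L$ and then using \eqref{nil}, we obtain $\|\Pi h\|\leq o(1)\|h\|+C\|F\|_*$. Since $\tau(\sigma h,h)=(L_\phi h-F,h)$, inequality \eqref{coer} yields
\[
\frac{c_0}2\|h\|^2\leq\tau(\sigma h,h)+C\|F\|_*^2 .
\]
This implies \eqref{gap}, because $10\lambda=c_0/4$. It also implies \eqref{krein}, once it is combined with $\tau\|h\|_2^2=(L_\phi h-F,\sigma h)\leq C\|h\|^2+\|F\|_*^2$ and divided by $\tau$.
\end{proof}

\noindent
We now fix integers $k\geq1$, $M\geq4k/\alpha$ and $K\geq5k/\alpha^2$, and we measure the fast part by
\[
\delta(t_0)=v^k+\sup_{t\in\R}\la t-t_0\ra^{-M}\|\eta(t)\| .
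\]
Then $v^k\leq\delta(t)\leq Cv$ and $\delta(t)\leq\la t-t_0\ra^M\delta(t_0)$. In the frame of $t_0$ we write $\delta=\delta(t_0)$, so that $\eta=\cO(\delta)$ and $\kappa^{K}\leq\kappa^{\alpha K}\leq\delta^2$.

Although $f$ is not smooth at $0$, it can be expanded to high order in directions that are dominated by a power of $\phi$ close to one. For $0\leq s\leq1$, let $Y_s$ be the space with norm $\|w/\phi^s\|_{L^\infty(D)}$. Set
\[
r=1-\frac{\alpha}{K+1},\qquad Y=H^1_0(D)\cap Y_r,\qquad T(w)=\sum_{j=0}^K\frac1{j!}f^{(j)}(\phi)[w,\dots,w].
\]
Note that $Y_1\subset L^2\cap Y_r$ with uniform bounds, because $\phi\leq Q$. As $K\geq5>p$, homogeneity gives, for all $w\in\mathbb C$,
\[
|f(\phi+w)-T(w)|\leq C\phi^{p-K-1}|w|^{K+1},\qquad|f'(\phi+w)-T'(w)|\leq C\phi^{p-K-1}|w|^{K},
\]
and $|f^{(j)}(\phi)|\leq C\phi^{p-j}$. Moreover $p-j(1-r)\geq1$ for $j\leq K+1$. Using also Lemma \ref{L3}, we see that $W=\cO_Y(\kappa)$ implies
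\begin{equation}\label{tay}
\begin{aligned}
T(W)-V_0W-F_0&=\cO_{Y_1}(\kappa),&\qquad T'(W)-V_0&=\cO_{L^\infty}(\kappa),\\
f(\phi+W)-T(W)&=\cO_{L^2}(\kappa^K),& f'(\phi+W)-T'(W)&=\cO_{L^\infty}(\kappa^K).
\end{aligned}
\end{equation}
The next result shows that $u$ has almost no intermediate frequencies.

\begin{proposition}\label{P1}
In the frame of any $t_0$ there are $\R^2$-valued functions $W=\cO_Y(\kappa)$ and $H=\cO(\delta)$ such that, with $A=\phi+W$ and $V=T'(W)$,
\begin{equation}\label{split}
u=A+H+\cO(\delta^{1+\alpha}),\qquad f(u)=T(W)+VH+\cO_{-1}(\delta^{1+\alpha}).
\end{equation}
The spectra of $A$, $T(W)$ and $V$ lie in $\{|\tau|\leq\lambda/2\}$, and the spectrum of $H$ lies in $\{|\tau|\geq3\lambda\}$.
\end{proposition}

\begin{proof}
Define $\tau_0$ by $2K^{K+1}\tau_0=\min\{\lambda/2,(1-r)/4\}$.

\emph{Step 1: low frequencies.} For $|\tau|\leq(1-r)/2$ let
\[
G_\tau=(1-\Delta_D-\tau\sigma)^{-1}=\int_0^\infty e^{-t+t\tau\sigma}e^{t\Delta_D}\,dt .
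\]
Since $F_0\geq0$, we have $e^{t\Delta_D}\phi\leq e^t\phi$, and Jensen's inequality gives $e^{t\Delta_D}\phi^s\leq e^{st}\phi^s$. So $G_\tau$ is uniformly bounded on $Y_s$ for $0\leq s\leq r$. It also maps $L^2$ to $H^1_0(D)$ and, by the Gaussian bound for the heat kernel, $L^q$ to $L^{\tilde q}$ whenever $0\leq1/q-1/\tilde q<2/N$. Multiplication by $V_0$ is bounded on each $L^q$ and maps $Y_s$ to $Y_{\min\{r,s+\alpha\}}$. Hence there is an integer $\ell=\ell(N,p)$ such that
\[
(G_\tau V_0)^\ell:L^2\to Y\qquad\text{and}\qquad E_\tau:=\sum_{j=0}^{\ell-1}(G_\tau V_0)^jG_\tau:Y_1\to Y
\]
are uniformly bounded. So are their derivatives in $\tau$, as $\partial_\tau G_\tau=G_\tau\sigma G_\tau$. We have
\begin{equation}\label{param}
E_\tau(L_\phi-\tau\sigma)=1-(G_\tau V_0)^\ell .
\end{equation}

\emph{Step 2: a fixed point equation.} By \eqref{gap} and symmetry, $R_\tau=(L_\phi-\tau\sigma)^{-1}:H^{-1}(D)\to H^1_0(D)$ exists for $\tau_0\leq|\tau|\leq10\lambda$, with bounded derivatives in $\tau$. Let $\mathcal R$ be the multiplier with symbol
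\[
\chi(\tau/\tau_0)E_\tau+\big(\chi(\tau/(4\lambda))-\chi(\tau/\tau_0)\big)R_\tau .
\]
It maps $\cO_{-1}(\rho)$ to $\cO(\rho)$, and it preserves $\R^2$-valued functions because $\bar\sigma=-\sigma$. By \eqref{param}, $R_\tau=E_\tau+(G_\tau V_0)^\ell R_\tau$ wherever both sides are defined. Hence $\mathcal R$ maps $\cO_{Y_1}(\rho)$ to $\cO_Y(\rho)$ on functions with spectrum in $\{|\tau|\leq(1-r)/4\}$.

By Lemmas \ref{L1} and \ref{L3}, $w=u-\phi=\cO(\kappa)$. It solves $(L_\phi-J\partial_t)w=f(u)-V_0w-F_0$. Applying $\mathcal R$ and using \eqref{param}, we find
\begin{equation}\label{fix}
w=W_0+H_0+\mathcal R\big(f(u)-V_0w-F_0\big).
\end{equation}
Here $W_0=\cO_Y(\kappa)$ is the image of $w$ under the multiplier $\chi(\tau/\tau_0)(G_\tau V_0)^\ell$, and $H_0=(1-\tilde P)w=(1-\tilde P)\eta=\cO(\delta)$.

\emph{Step 3: iteration.} For $0\leq j<K$ define
\[
W_{j+1}=W_0+\mathcal R\big(T(W_j)-V_0W_j-F_0\big),\qquad H_{j+1}=H_0+\mathcal R\big((T'(W_j)-V_0)H_j\big).
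\]
Since $T$ is a polynomial of degree at most $K$, induction shows that $W_j$ has spectrum in $\{|\tau|\leq2K^j\tau_0\}$ and $H_j$ has spectrum in $\{|\tau|\geq4\lambda-2jK^K\tau_0\}$. By \eqref{tay} and Step 2, $W_j=\cO_Y(\kappa)$ and $H_j=\cO(\delta)$. Let $d_j=w-W_j-H_j=\cO(\kappa)$. By \eqref{fix} and \eqref{tay}, we have $d_{j+1}=\mathcal Rg_j$ with
\begin{align*}
g_j&=f(u)-T(W_j)-T'(W_j)H_j-V_0d_j\\
&=\big[f(u)-f(u-d_j)-V_0d_j\big]+\Theta(\phi+W_j,H_j)+\cO_{L^2}(\kappa^K).
\end{align*}
If $d_j=\cO(\rho)$, then \eqref{hold} gives $g_j=\cO_{-1}(\kappa^\alpha\rho+\delta^{1+\alpha})$. Therefore $d_K=\cO(\kappa^{\alpha K}+\delta^{1+\alpha})=\cO(\delta^{1+\alpha})$ and $g_K=\cO_{-1}(\delta^{1+\alpha})$. We take $W=W_K$ and $H=H_K$.
\end{proof}

\noindent
Applying $P$ and $\partial_tP$ to \eqref{split}, and using the location of the spectra, we obtain
\begin{equation}\label{slow}
\begin{aligned}
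U&=A+\cO(\delta^{1+\alpha}),&\qquad Pf(u)&=f(A)+\cO_{-1}(\delta^{1+\alpha}),\\
\partial_tU&=\partial_tA+\cO(\delta^{1+\alpha}),&\partial_tPf(u)&=f'(A)\partial_tA+\cO_{-1}(\delta^{1+\alpha}).
\end{aligned}
\end{equation}
Here we used \eqref{tay} and $\partial_tA=\partial_tPW=\cO_Y(\kappa)$. Note also that $|A(0)|\leq2Q(0)$. We introduce two quantities which do not depend on the frame:
\[
\cN(t)=(\sigma\zeta(t),\zeta(t)),\qquad\cE(t)=S(U(t))+\la J\partial_tU(t),\eta(t)\ra .
\]

\begin{lemma}\label{L5}
In the frame of any $t_0$ we have $\cN-\cN(0)=\cO(\delta^{2+\alpha})$, $|\cN(0)|\leq C\delta^2$ and
\[
\|\eta(0)\|_2^2\leq C|\cN(0)|+C\delta^{2+\alpha}.
\]
\end{lemma}

\begin{proof}
By Proposition \ref{P1}, $P_+$ annihilates $A$ and $T(W)$, and $P_+(VH)=VP_+H$. We apply $P_+$ to the equation for $u$ and use \eqref{split} and \eqref{hilb}. This gives
\[
\sigma\,\ii\partial_t\zeta=(1-\Delta_D-V)\zeta+g,\qquad\int_t^{t+1}\|g\|_*^2=\cO(\delta^{2+2\alpha}),\qquad\int_t^{t+1}\|\zeta\|^2=\cO(\delta^2).
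\]
In particular $\cN$ and $\|\zeta\|_2^2$ are locally absolutely continuous. As $V$ is real and symmetric, $\dot{\cN}=2\operatorname{Im}(g,\zeta)$, which proves the first claim. Likewise $|\frac d{dt}\|\zeta\|_2^2|\leq C\|\zeta\|_2^2+2\|g\|_*\|\zeta\|$ for $|t|\leq1$, so
\begin{equation}\label{point}
\|\zeta(0)\|_2^2\leq C\int_{-1}^1\|\zeta\|_2^2+C\delta^{2+\alpha}.
\end{equation}
This proves the second claim.

Let $\omega(t)=(1+\ii t/t_1)^{-l}$, with an integer $l$ and $t_1\geq1$ to be chosen. Its spectrum lies in $[0,\infty)$, and $|\dot\omega|\leq(l/t_1)|\omega|$. For large $l$, the function $\omega\zeta$ belongs to $L^2(\R;H^1_0(D))$, has spectrum in $[\lambda,\infty)$, and satisfies
\[
(L_\phi-\sigma\,\ii\partial_t)(\omega\zeta)=\omega(V-V_0)\zeta-\omega g-\ii\dot\omega\sigma\zeta .
\]
Inequality \eqref{krein} and Plancherel's theorem give
\[
\int|\omega|^2\|\zeta\|_2^2\leq C_2\int|\omega|^2\cN+3C_3\int|\omega|^2\Big(\|g\|_*^2+\Big(\frac{l^2}{t_1^2}+\|V-V_0\|_\infty^2\Big)\|\zeta\|_2^2\Big).
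\]
By \eqref{tay} there is $c>0$, independent of $l$ and $t_1$, such that $\|V-V_0\|_\infty\leq C\kappa^{1/2}$ for $|t|\leq v^{-c}$. Choose $l$ so large that $|\omega|^2$ is integrable against all the polynomial weights involved, and that the region $|t|\geq v^{-c}$ contributes at most $Cv^k\delta^2\leq C\delta^{2+\alpha}$ to the last integral. Then choose $t_1$ with $3C_3l^2/t_1^2\leq1/4$. For small $v$, the remaining terms containing $\zeta$ are absorbed by the left-hand side. Using the first claim, we obtain $\int|\omega|^2\|\zeta\|_2^2\leq C|\cN(0)|+C\delta^{2+\alpha}$. We conclude by \eqref{point} and $\|\eta\|_2\leq2\|\zeta\|_2$.
\end{proof}

\begin{lemma}\label{L6}
At every time,
\[
|\dot{\cE}|+\Big|S(u)-\cE-\frac12\|\eta\|^2\Big|\leq C\|\eta\|_2^2+C\delta^{2+\alpha}.
\]
\end{lemma}

\begin{proof}
The function $U$ is smooth in time with values in $H^1_0(D)$. From $J\partial_tU=(1-\Delta)U-Pf(u)$ and $J\partial_t\eta=(1-\Delta)\eta-(1-P)f(u)$ we get
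\[
\frac d{dt}S(U)=\la Pf(u)-f(U),\partial_tU\ra,\qquad\frac d{dt}\la J\partial_tU,\eta\ra=\la(1-P)f(u),\partial_tU\ra-\la\partial_tPf(u),\eta\ra .
\]
We add these identities and evaluate at $t=0$ in the frame of $t_0$. By \eqref{slow},
\[
\dot{\cE}=\la f(u)-f(U),\partial_tU\ra-\la\partial_tPf(u),\eta\ra=\la\Theta(A,u-A)-\Theta(A,U-A),\partial_tA\ra+O(\delta^{2+\alpha}).
\]
Let $h$ be $u-A$ or $U-A$. Then $\|h\|\leq C\delta$ and $\|h\|_2\leq\|\eta\|_2+C\delta^{1+\alpha}$. Where $|W|\leq\phi/2$ we have $|\partial_tA|\leq C\phi^r\leq C|A|^{1-\alpha}$. By \eqref{theta}, this set contributes at most $C\|\eta\|_2^2+C\delta^{2+\alpha}$. Where $|W|>\phi/2$ we have $\phi^{1-r}\leq C\kappa$, and since $r\geq5/6$,
\[
|\partial_tA|\leq CQ^{1/2}\phi^{1/3}\leq C\kappa^{K/3}Q^{1/2}\leq C\delta Q^{1/2}.
\]
As $\|\Theta(A,h)\|_{(p+1)/p}\leq C\delta^{1+\alpha}$, this set contributes at most $C\delta^{2+\alpha}$. This proves the bound on $\dot{\cE}$.

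Next, Taylor's formula and $|U|\leq C+|U-A|$ give
\[
\Big|S(u)-S(U)-\la S'(U),\eta\ra-\frac12\|\eta\|^2\Big|\leq C\int\big(|U|^{p-1}|\eta|^2+|\eta|^{p+1}\big)\leq C\|\eta\|_2^2+C\delta^{p+1}.
\]
Finally $\|S'(U)-J\partial_tU\|_*=\|Pf(u)-f(U)\|_*\leq C\delta^{1+\alpha}$ by \eqref{slow}.
\end{proof}

\noindent
We can now prove that the fast part stays small, also during the impacts.

\begin{proposition}\label{P2}
Let $n\geq1$, $k\geq6n/\alpha$ and $m\geq21k$, and let $M$ be large in terms of $k$. Then, for small $v$,
\[
\delta(t)+|S(u(t))-S_0|\leq v^n\qquad\text{for all }|t|\leq v^{-n}.
\]
\end{proposition}

\begin{proof}
Consider first the frame of the initial time. Arguing as in Lemma \ref{L1}, we deduce from \eqref{data} that $Q\leq Cv^m$ outside $D$. Hence $B_{10k|\log v|}(0)\subset D$. Lemma \ref{L2}(a), with $(\gamma,a,\xi,\beta)=(0,0,\xi_0,0)$, gives $\eta=(1-P)h+(1-P)\Sigma=\cO(v^k)$. The constants here do not involve $M$. So $\delta(0)\leq Cv^k$ if $M$ is large enough.

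We return to the original time variable and introduce the continuous function
\[
\cG=v^{2k}+|\cN|+|S_0-\cE|.
\]
Lemmas \ref{L5} and \ref{L6} give $\cG(0)\leq Cv^{2k}$. Since $S(u(t))\leq S_0$, they also give
\begin{equation}\label{b1}
\|\eta(t)\|^2+|S(u(t))-S_0|\leq C\cG(t)+C\delta(t)^{2+\alpha}.
\end{equation}
Summing the increments of $\cN$ over unit intervals, and then integrating the bound on $\dot{\cE}$, we get
\begin{equation}\label{b2}
\cG(t)\leq C\la t-t_0\ra^2\Big(\cG(t_0)+\sup_{[t_0,t]}\delta^{2+\alpha}\Big)\qquad\text{for all }t,t_0,
\end{equation}
where $[t_0,t]$ is the interval with these endpoints.

We claim that $\delta(t_0)^2\leq C\cG(t_0)$ for all $t_0$. If $\la t-t_0\ra\geq v^{-\alpha/4}$, then $\la t-t_0\ra^{-M}\|\eta(t)\|\leq v^k$. Otherwise \eqref{b1}, \eqref{b2} and the properties of $\delta$ yield
\[
\la t-t_0\ra^{-2M}\|\eta(t)\|^2\leq C\cG(t_0)+Cv^{\alpha/2}\delta(t_0)^2 .
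\]
Taking the supremum over $t$ proves the claim. Now \eqref{b2} gives
\[
\cG(t)\leq Cv^{-2n}\Big(v^{2k}+\sup_{[0,t]}\cG^{1+\alpha/2}\Big)\qquad\text{for }|t|\leq v^{-n}.
\]
If $\cG\leq v^k$ on $[0,t]$, the right-hand side is at most $Cv^{k+n}\leq v^k/2$. By continuity, $\cG\leq v^k$ for all $|t|\leq v^{-n}$. The claim and \eqref{b1} complete the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T1} concluded}
We apply Proposition \ref{P2} with $n+2$ in place of $n$. Let $t_0$ be a time as in the theorem. In its frame we have $\eta=\cO(v^{n+2})$ and $B_{10(n+2)|\log v|}(0)\subset D$. The partial derivatives at the origin of the map $(\gamma,a,\xi,\beta)\mapsto\Pi(\Sigma(0)-Q)$ are $iQ$, $-\partial_jQ$, $ix_jQ$ and $\Lambda Q$, which form a basis of $\cZ$. By the inverse function theorem there is $\Sigma$ as in \eqref{sol} with $\Pi(u(0)-\Sigma(0))=0$. Lemma \ref{L2}(b) gives $\|u(0)-\Sigma(0)\|\leq Cv^{n+2}$.

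Conservation of mass and $\la\Lambda Q,Q\ra\neq0$ now imply $\beta=O(v^{n+2})$. Since $S(e^{i\xi\cdot x}Q)=S(Q)+\frac12|\xi|^2\|Q\|_2^2$ and $|S(u)-S_0|\leq v^{n+2}$, we get $|\xi|^2=v^2+O(v^{n+2})$. Replacing $\beta$ by $0$ and $\xi$ by $v\xi/|\xi|$ changes $\Sigma(0)$ by $O(v^{n+1})$ in $H^1$. The theorem follows. \qed

\section{Proof of Theorem \ref{T2}}\label{S3}

\subsection{Preliminary results}
From now on, constants may also depend on $\Omega$ and on the test fields. The domains $D=\Omega/\eps$ satisfy \eqref{thick} with $\mu$ independent of small $\eps$. By scaling the multiplicative trace inequality of $\Omega$, they also satisfy $\|h\|_{L^2(\partial D)}\leq C\|h\|$ uniformly.

We use the Rellich--Ne\v cas theorem in the following form; see \cite[Theorem 4.24]{mcl}, and \cite[Appendix A]{ms} for the density argument. If $\varphi\in H^1_0(D)$ and $\Delta\varphi\in L^2(D)$, then $\partial_\nu\varphi\in L^2(\partial D)$, and for every smooth field $X$ with $X$ and $\nabla X$ bounded,
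\begin{equation}\label{rel}
\la-\Delta\varphi,2X\cdot\nabla\varphi\ra=-\int_{\partial D}|\partial_\nu\varphi|^2X\cdot\nu+\int_D\Big(2\sum_{j,l}\partial_jX_l\operatorname{Re}(\partial_j\varphi\,\partial_l\bar\varphi)-|\nabla\varphi|^2\operatorname{div}X\Big).
\end{equation}

We choose $m$ by applying Proposition \ref{P2} with an integer $n'\geq3+(n+2)/\varsigma$, and we call the times $|t|\leq v^{-n'}$ \emph{admissible}. At these times
\begin{equation}\label{neg}
\delta(t)+|S(u(t))-S_0|\leq\eps^2v^3 .
\end{equation}
Let $\tilde f(z)=\min\{|z|,2Q(0)\}^{p-1}z$, which is globally Lipschitz. Set
\[
\tilde U=(1-\Delta_D)^{-1}\big(J\partial_tU+\tilde f(U)\big),\qquad\Gamma(t)=\|\partial_\nu\tilde U(t)\|_{L^2(\partial D)},\qquad b=J\partial_tU-S'(U).
\]
We regard $b$ as an element of $H^{-1}(\R^N)$, so that it contains the reaction of the wall. By Lemma \ref{L1}, $\|b\|_{H^{-1}(\R^N)}\leq Cv$ at all times. For a smooth field $X$, bounded together with its derivatives, we put
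\[
\cP(\varphi)=\int\operatorname{Im}(\bar\varphi\nabla\varphi),\qquad\cP_X(\varphi)=\int X_\eps\cdot\operatorname{Im}(\bar\varphi\nabla\varphi),\qquad X_\eps(x)=X(\eps x).
\]

\begin{lemma}\label{L7}
We have $\|b\|_{H^{-1}(\R^N)}\leq C(\Gamma+\delta)$ and
\[
\Big|\frac d{dt}\cP_X(U)+\int_{\partial D}|\partial_\nu\tilde U|^2X_\eps\cdot\nu\Big|\leq C\eps\int_{\operatorname{supp}\nabla X_\eps}\big(|\nabla U|^2+|U|^2\big)+C\delta .
\]
\end{lemma}

\begin{proof}
At time $0$ in the frame of $t_0$ we have $\tilde f(A)=f(A)$. By \eqref{slow}, the functions $Pf(u)$, $f(U)$ and $\tilde f(U)$ are thus within $C\delta$ of each other in $H^{-1}(\R^N)$. Since $U=(1-\Delta_D)^{-1}(J\partial_tU+Pf(u))$, it follows that $\|\tilde U-U\|\leq C\delta$. Green's formula gives
\[
(1-\Delta)\tilde U=J\partial_tU+\tilde f(U)+\partial_\nu\tilde U\,\mathcal H^{N-1}|_{\partial D}\qquad\text{in }\R^N,
\]
and the first claim follows from the trace inequality. Next, an integration by parts gives
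\[
\frac d{dt}\cP_X(U)=\la J\partial_tU,2X_\eps\cdot\nabla U+U\operatorname{div}X_\eps\ra .
\]
Up to an error $O(\delta)$, this equals $\la(1-\Delta_D)\tilde U-\tilde f(\tilde U),2X_\eps\cdot\nabla\tilde U+\tilde U\operatorname{div}X_\eps\ra$. We apply \eqref{rel}, and we integrate the other terms by parts, using that $z-\tilde f(z)$ is the gradient of a function bounded by $C|z|^2$. Each interior term is then at most quadratic in $(\tilde U,\nabla\tilde U)$ and contains a derivative of $X_\eps$. This proves the second claim.
\end{proof}

\noindent
When the reaction of the wall is small, all the excess energy is kinetic. To express this, let
\[
\varrho(t)=v^\alpha+\frac1v\int_\R\la t-t'\ra^{-2}\|b(t')\|_{H^{-1}(\R^N)}\,dt'\leq C .
\]

\begin{lemma}\label{L8}
At admissible times, and for every $R>0$,
\[
\Big||\cP(U)|-v\|Q\|_2^2\Big|\leq Cv\varrho,\qquad\|U\|_{H^1(\{|x-a(t)|>R\})}\leq Cv\varrho+Ce^{-R/2}.
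\]
\end{lemma}

\begin{proof}
In the frame of an admissible $t_0$, the function $w=U-Q=\cO(v)$ has spectrum in $[-2\lambda,2\lambda]$. It solves $J\partial_tw=Lw+b+\cO_{-1}(v^{1+\alpha})$ in $\R^N$. Since $\Pi$ commutes with $JL$, the function $w^\perp=(1-\Pi)w$ satisfies
\[
(\tilde L-J\partial_t)w^\perp=J(1-\Pi)J\big(b+\cO_{-1}(v^{1+\alpha})\big).
\]
Applying the multiplier $\chi(\tau/(4\lambda))(\tilde L-\tau\sigma)^{-1}$, now on $\R^N$, we get $\|w^\perp(0)\|\leq Cv\varrho$. Thus
\[
w(0)=z+i\xi\cdot xQ+\beta\Lambda Q+O(v\varrho)\quad\text{in }H^1,\qquad z\in\ker L,\quad\|z\|+|\xi|+|\beta|\leq Cv .
\]
This proves the second estimate. Conservation of mass gives $\la w(0),Q\ra=O(v^2)$, hence $\beta=O(v\varrho)$. Therefore
\[
\cP(U)=\xi\|Q\|_2^2+O(v\varrho),\qquad S(U)-S(Q)=\tfrac12\la Lw,w\ra+O(v^{2+\alpha})=\tfrac12|\xi|^2\|Q\|_2^2+O(v^2\varrho).
\]
By \eqref{neg}, we also have $S(U)-S(Q)=\frac12v^2\|Q\|_2^2+O(v^3)$. So $|\xi|=v+O(v\varrho)$, which gives the first estimate.
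\end{proof}

\subsection{Proof of Theorem \ref{T2} concluded}
We begin with (ii). We write $\eps=\eps_j$ and regard all quantities as functions of $s$, through $t=(s_j+s)/(2\eps v)$. For large $j$, bounded values of $s$ correspond to admissible times. By Lemma \ref{L1}, $|q^\eps(s)-q^\eps(s')|\leq C|s-s'|+C\eps v$. Hence, along a subsequence, $q^\eps(s_j+\cdot)$ converges locally uniformly to a Lipschitz curve $q:\R\to\overline\Omega$. Set
\[
\pi=\frac{\cP(U)}{v\|Q\|_2^2},\qquad\pi_X=\frac{\cP_X(U)}{v\|Q\|_2^2}.
\]
Let $I$ be a compact interval, and let $X$ be equal to a constant vector $e$ in a neighbourhood of $q(I)$. We apply Lemmas \ref{L7} and \ref{L8}, with $R=c/\eps$, and note that $e^{-c/\eps}=o(v)$ for every $c>0$ by \eqref{regime}. With \eqref{neg}, we find that, uniformly on $I$, $|\pi|\leq C$, $\pi_X=e\cdot\pi+O(v)$ and
\begin{equation}\label{force}
\frac{d\pi_X}{ds}=-\frac1{2\eps v^2\|Q\|_2^2}\int_{\partial D}|\partial_\nu\tilde U|^2X_\eps\cdot\nu+O(\varrho^2)+o(1).
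\end{equation}

Near each point of $\partial\Omega$ there is a constant vector $e$ with $e\cdot\nu\leq-1$ a.e. A partition of unity then yields a field $X$ that is constant near any prescribed point and satisfies $X\cdot\nu\leq-1$ a.e.\ on $\partial\Omega$. For a half-space, a constant field suffices. We integrate \eqref{force} with such fields over short intervals and use $\varrho\leq C$. By a covering argument,
\begin{equation}\label{press}
\int_I\Gamma^2\,ds\leq C_I\,\eps v^2\qquad\text{for every compact interval }I .
\end{equation}
By Lemma \ref{L7}, the uniformly bounded functions $v^{-1}\|b\|_{H^{-1}(\R^N)}$ thus tend to $0$ in $L^2_{\rm loc}(ds)$. In the variable $s$, the kernel in the definition of $\varrho$ has fixed mass and concentrates at the origin. Hence $\varrho\to0$ in $L^2_{\rm loc}(ds)$.

With $X$ constant, \eqref{force} and \eqref{press} show that $\pi$ is bounded in $W^{1,1}_{\rm loc}$. By Helly's theorem, $\pi\to\pi_\infty$ a.e.\ along a further subsequence, and $|\pi_\infty|=1$ a.e.\ by Lemma \ref{L8}. Let $h\in C_c^\infty(\R^N)$ be real, with $h(y)=e\cdot y$ near $q(I)$. Testing the equation with $Jh(\eps x)u$ gives
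\[
\frac d{ds}\int h(\eps x)|u|^2\,dx=\frac1v\cP_{\nabla h}(u)=\|Q\|_2^2\,e\cdot\pi+o(1)\qquad\text{on }I.
\]
By \eqref{orb}, the integral on the left converges to $\|Q\|_2^2\,e\cdot q(s)$. So $\dot q=\pi_\infty$, and $|\dot q|=1$ a.e.

Finally, suppose that $q(I)\subset B$ and $e\cdot\nu\leq0$ a.e.\ on $\partial\Omega\cap B$. Take $X=\theta e$, where $0\leq\theta\in C_c^\infty(B)$ equals $1$ near $q(I)$. The boundary term in \eqref{force} is nonnegative, and the other terms tend to $0$ in $L^1(I)$. Hence $e\cdot\dot q$ is nondecreasing on $I$. This proves (ii).

To prove (i), we take $s_j=0$ and show that every limit $q$ is the billiard trajectory. Clearly $q(0)=q_0$, and $\pi(0)\to e_0$. Near $s=0$ we may take $X$ with compact support in $\Omega$ in \eqref{force}, so $\dot q=e_0$ there. While $q\in\Omega$, both $e\cdot q$ and $-e\cdot q$ are locally convex for every $e$, and the motion is rectilinear.

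Suppose that $q$ arrives transversally at a point near which $\partial\Omega$ is $C^1$, and let $\nu_0$ be the normal there. Every $e$ with $e\cdot\nu_0<0$ satisfies $e\cdot\nu\leq0$ in a small ball around this point. Such vectors span $\R^N$, so the one-sided limits $\dot q^\pm$ exist, and they are unit vectors. Moreover $e\cdot(\dot q^+-\dot q^-)\geq0$ for all these $e$, so $\dot q^+-\dot q^-$ is parallel to $\nu_0$. As $q$ stays in $\overline\Omega$, we have $\dot q^+\cdot\nu_0\leq0<\dot q^-\cdot\nu_0$. Therefore
\[
\dot q^+=\dot q^--2(\dot q^-\cdot\nu_0)\nu_0 ,
\]
and $q$ re-enters $\Omega$ immediately. Induction on the reflections identifies $q$ on $[0,s_*]$. Since the limit is unique, the whole family converges. \qed

\begin{proof}[Proof of Corollary \ref{C}]
The solution $\Psi$ is odd in $x_N$. Its restriction $\psi$ to $D=\{x_N>0\}$ is a weak solution satisfying \eqref{regime} with $\eps=v$, and \eqref{data} with any fixed $m$ if $v$ is small. The tangential components of $\cP(\psi)$ are constant, and the component $\cP(\psi)_N$ is nondecreasing. For odd $H^2$ solutions this follows from \eqref{rel} with constant $X$. The general case follows by persistence of $H^2$ regularity and continuous dependence in $H^1(\R^N)$ \cite[Chapters 4--5]{caz}.

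By the proof of Theorem \ref{T2}, $\pi\to e_0^*$ in $L^1_{\rm loc}$ after the reflection. So there is a time $t_1\leq Cv^{-2}$ at which $a_N(t_1)\geq c/v$ and $\cP(\psi(t_1))_N>0$. Theorem \ref{T1} gives $|\cP(\psi(t_1))|=v\|Q\|_2^2+O(v^{2n+2})$. Hence $\cP(\psi(t_1))=\xi_1\|Q\|_2^2+O(v^{2n+2})$, where $\xi_1=ve_0^*$. The function $\xi_1\cdot\cP(\psi)$ is nondecreasing, so for $t\geq t_1$
\[
S(e^{-i\xi_1\cdot x}\psi(t))=S(\psi(t))-\xi_1\cdot\cP(\psi(t))+\tfrac12v^2\|\psi(t)\|_2^2\leq S(Q)+Cv^{2n+2}.
\]
After normalizing the mass, \eqref{wein} shows that $\psi(t)$ is within $Cv^{n+1}$ of some $e^{i(\gamma+\xi_1\cdot x)}Q(\cdot-a)$. Since $\psi$ vanishes outside $D$, we have $a_N>0$. We conclude from $\Psi(t,x)=\psi(t,x)-\psi(t,x^*)$.
\end{proof}

\end{document}
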